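# The Choquet–Deny property for locally compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition, in terms of conjugation, for a second countable locally compact group to be Choquet–Deny. This answers a question of Bénard and Frisch. We deduce an explicit classification of the compactly generated Choquet–Deny groups, and answer a question of Jaworski and Raja. We also show that a logarithmic moment suffices in Guivarc'h's theorem on nilpotent Lie groups, and that no smaller power of the logarithm does.

## 1. Introduction

All groups are locally compact and second countable. For a probability measure $\mu$ on $G$, let $G_\mu$ be the closed subgroup generated by its support. A function $f$ is *harmonic* if $f(g)=\int f(gs)\,d\mu(s)$. The measure is *Liouville* if every bounded continuous harmonic function is right $G_\mu$-invariant. The group is *Choquet–Deny* (CD) if every $\mu$ is Liouville.

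Two variants of CD restrict to *adapted* measures ($G_\mu=G$) or to *non-degenerate* measures (the support generates a dense subsemigroup).

Write $G^0$ for the identity component, and $B(G)$ for the normal subgroup of elements with relatively compact conjugacy class. The group is *distal* if no nontrivial conjugacy class accumulates at $e$.

### Previous results

- A countable group is CD if and only if it has no nontrivial ICC quotient. In particular, a finitely generated group is CD if and only if it is virtually nilpotent. This is due to Jaworski [J] and Frisch–Hartman–Tamuz–Vahidi Ferdowsi [FHTV].
- A compactly generated totally disconnected group that is *assumed* to have polynomial growth is CD if and only if it is distal (Jaworski–Raja [JR]). Their result also covers metabelian and generalized $\overline{FC}$ totally disconnected groups.
- On a connected Lie group, all adapted measures are Liouville if and only if $[G,G]\subset B(G)$ (Bénard–Frisch [BF], 2026).
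- On a nilpotent group, a measure with a finite moment of some positive order is Liouville (Guivarc'h [G]; see also [BB]).

Bénard and Frisch ask whether there is a common conjugacy-dynamical criterion for locally compact groups that recovers the first three results. Jaworski and Raja [JR, §3] leave open whether CD is equivalent to its adapted variant.

### New results

A *word* is a finite, possibly empty, sequence $w=(i_1,\dots,i_k)$ of **distinct** indices. Put $w(x)=x_{i_1}\cdots x_{i_k}$. For sets $A_j\subset G$, let $\limsup A_j$ be the set of subsequential limits of sequences $a_j\in A_j$.

**Definition.** Let $T\subset G$ be a nonempty closed subsemigroup. A closed subgroup $H$ *absorbs* $T$ if, for every $n$ and a dense set of $x\in T^n$, there is a sequence $g_j\in T$ such that, for all words $w,w'$,
$$\limsup\, g_jw(x)H\subset H,\qquad \limsup\, g_jw(x)Hw'(x)^{-1}g_j^{-1}\subset H. \tag{1}$$
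We call such tuples $x$ *admissible*.

**Theorem A.** For a nonempty closed subsemigroup $T\subset G$, the following are equivalent.

(a) Some measure whose support generates a dense subsemigroup of $T$ is not Liouville.

(b) Some compact metrizable $G$-space contains a point $z$, not fixed by $T$, with the following property. For every $n$ and a dense set of $x\in T^n$, there are $g_j\in T$ with $g_jw(x)z\to z$ for all words $w$.

(c) Some closed subgroup that does not contain $T$ absorbs $T$.

Call $T$ *Liouville* when these conditions fail. Thus $G$ is CD exactly when every closed subgroup contains all the semigroups it absorbs. For the adapted variant one tests only those $T$ that generate a dense subgroup. For the non-degenerate variant one tests only $T=G$.

**Theorem B.** A compactly generated group $G$ is CD if and only if:

1. $G$ has polynomial growth;
2. $G$ is distal;
3. some open subgroup $G_1$ of finite index satisfies $[G_1,G^0]\subset B(G)$.

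For totally disconnected groups, condition 3 is vacuous, and we obtain the criterion of [JR] without its structural hypotheses. For connected Lie groups, condition 3 is the condition of [BF]. The ICC criterion is recovered from Theorem A in §3.

**Theorem C.** There is a compactly generated Lie group $G$, with a nilpotent subgroup $G^+$ of index two, such that:

- all adapted measures on $G$ are Liouville;
- all non-degenerate measures on $G^+$ are Liouville;
- some adapted measure on $G^+$ is not Liouville.

So the three versions of the Choquet–Deny property are pairwise inequivalent.

Let $|g|$ denote word length for a compact generating set, and let $U_4$ be the group of upper unitriangular $4\times4$ matrices.

**Theorem D.** (a) On a compactly generated nilpotent Lie group, $\mu$ is Liouville whenever
$$\liminf_{R\to\infty}\ \mu(|g|>R)\log R=0.$$
In particular, this holds if $\int\log(2+|g|)\,d\mu<\infty$.

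(b) For every $0<\alpha<1$, some non-Liouville measure on $U_4(\mathbb R)$ satisfies $\int\log^\alpha(2+|g|)\,d\mu<\infty$.

### Related work and sources of the ideas

A related dichotomy appears in Handelman [H]. He restricts a walk on the discrete Heisenberg group to a one-sided piece, the walk $g+h$. There, paths whose positions have *unique antecedents* give extremal space-time harmonic functions that do not come from characters. In the opposite direction, he controls central translations by rewriting long words, and relates bounded translation operators to boundedness on conjugacy classes.

Our criterion resembles this dichotomy. Condition (1) lets us construct a walk whose antecedents can be recovered modulo $H$ with positive probability. Passing to a one-sided semigroup gives the obstruction behind the finite-index requirement in Theorem B, and the examples in Theorems C and D. No theorem of [H] is used.

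The use of record steps is from [FHTV]. Fractal measures and simultaneous escape of generic words are from [BF]. Limit functions and periods go back to Azencott, Guivarc'h and Raugi [G, R]. The contraction obstruction is from [JR]. Allowing a semigroup $T$ and a non-normal subgroup $H$ is what makes the criterion both necessary and sufficient.

### Results we quote

Besides the theorems of Gromov and Gleason–Yamabe and the finitely generated case of [FHTV], we use the following.

**(F1)** [L1, Theorem 1]. A compactly generated Lie group has polynomial growth if its component group does and all eigenvalues of all $\operatorname{Ad}g$ have modulus one.

**(F2)** [L2, Propositions 1, 2 and Theorem 2; L3, Theorem 2]. Let $G$ be compactly generated of polynomial growth. Its closed subgroups have the same two properties. It has a largest compact normal subgroup $C$. The quotient $G/C$ is a closed cocompact subgroup of some $N\rtimes K$, where $N$ is a connected, simply connected nilpotent Lie group and $K$ is compact and acts faithfully on $N$.

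**(F3)** [RS, Theorem 4.1 and Corollary 3.4]. A compactly generated group of polynomial growth is distal if $z^ncz^{-n}\to e$ always implies $c=e$.

**(F4)** [CH, §8.A]. A group with a compact open normal subgroup and finitely presented quotient is compactly presented. If $G$ is compactly generated and $G/N$ is compactly presented, then $N$ is the normal closure of a compact set.

## 2. Proof of Theorem A

Let $X_n=\xi_1\cdots\xi_n$ be the random walk with step law $\mu$. By left convolution, it suffices to test the Liouville property on bounded harmonic functions $f$ that are left uniformly continuous, meaning $\sup_g|f(ug)-f(g)|\to0$ as $u\to e$.

For such $f$, put $(g\cdot f)(x)=f(xg)$. By Arzelà–Ascoli, the closure $\mathcal X$ of $G\cdot f$ under locally uniform convergence is a compact metrizable $G$-space. By martingale convergence, $X_n\cdot f$ converges almost surely to some $Z\in\mathcal X$, and
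$$f=\mathbb EZ,\qquad Z=X_n\cdot Z^{(n)}. \tag{2}$$
Here $Z^{(n)}$ is independent of $X_n$ and has the same law $\nu$ as $Z$.

### (a) implies (b)

Choose $f$ as above that is not $T$-invariant. Replacing $\mu$ by $\sum_{m\ge1}2^{-m}\mu^{*m}$, we may assume $\operatorname{supp}\mu=T$.

Take $(x,z)$ with law $\mu^{\mathbb N}\otimes\nu$, independently of the walk. Since the indices in a word are distinct, $w(x)z$ has law $\nu$. By (2), the pair $(X_n\cdot f,\ X_nw(x)z)$ has the same law as $(X_n\cdot f,\ Z)$. Hence $X_nw(x)z\to Z$ in probability. Along a suitable subsequence, this holds almost surely for all words.

For fixed $(x,z)$, consider the set of $z'\in\mathcal X$ for which some sequence $g_j\in T$ satisfies $g_jw(x)z\to z'$ for all $w$. This set is closed, by a diagonal argument. By Fubini, for almost every $(x,z)$ it has full $\nu$-measure. It then contains $\operatorname{supp}\nu$, and hence $z$.

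Thus almost every $z$ has the property in (b). Since $f=\mathbb EZ$ is not fixed by $T$, a set of $z$ of positive measure is not fixed by $T$.

### (b) implies (c)

Let $H$ be the stabilizer of $z$, and let $h_j\in H$. If $g_jw(x)h_j\to u$ along a subsequence, then $uz=\lim g_jw(x)z=z$. If instead $u_j=g_jw(x)h_jw'(x)^{-1}g_j^{-1}\to u$, then
$$uz=\lim u_jg_jw'(x)z=\lim g_jw(x)z=z.$$
In both cases $u\in H$.

### A separation lemma

**Lemma 1.** Let $\mathcal A$ be the set of all positions $X_n$, $n\ge0$, of the paths in some event of positive probability. If $\overline{\mathcal A\mathcal A^{-1}}$ omits a point $d\in G_\mu$, then $\mu$ is not Liouville.

*Proof.* Choose an open identity neighbourhood $U$ with $U\mathcal A\cap Ud\mathcal A=\varnothing$. The bounded Borel function
$$f(g)=\mathbb P(gX_n\in U\mathcal A\text{ for all large }n)$$
is harmonic. It is positive on $U$ and less than $1$ on $Ud$.

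Suppose $\mu$ is Liouville. Left convolution shows that, for each $s\in G_\mu$, $f(gs)=f(g)$ for almost every $g$. By Fubini, for almost every $g$ the martingale $f(gX_n)$ is constant. By Lévy's zero–one law its limit is $0$ or $1$. So $f=1$ almost everywhere on $U$ and $f=0$ almost everywhere on $Ud$. This contradicts invariance under $d$. ∎

### (c) implies (a)

Fix $d\in T\setminus H$. Choose a relatively compact open neighbourhood $D$ of $d$, and relatively compact symmetric identity neighbourhoods $V_k$, such that
$$V_0D\cap H=\varnothing,\qquad V_k^2\subset V_{k-1}.$$
Fix a metric on $T$, and a base $O_1,O_2,\dots$ of nonempty open subsets of $T$.

**Letters.** A random *letter* consists of a label $\ell\in\mathbb Z\setminus\{0\}$ and digits $t_1,t_2,\dots$, all independent. The digit $t_k$ is uniform on $4^k$ values. For $k\ge1$,
$$\mathbb P(\ell\ge k)=\tfrac12k^{-1/4},\qquad \mathbb P(\ell\le-k)=2^{-k}.$$
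Call an infinite sequence of letters, with labels $\ell_1,\ell_2,\dots$, *good* if for every $n\ge1$:

- $\max_{i\le n}\ell_i$ is at least $n$ and is attained exactly once;
- $\ell_n>-n$;
- the first $n$ letters have distinct $n$-th digits.

An independent sequence is good with positive probability. To see this, condition on $\ell_1=K$. The first requirement fails with probability at most
$$\sum_{n>K}(1-\tfrac12n^{-1/4})^{n-1}+\sum_{n\ge1}\max(n,K)^{-5/4},$$
which tends to zero as $K\to\infty$. The second fails with probability at most $1/2$. The third fails with probability at most $\sum_n\binom n24^{-n}<1/6$.

**Cells.** The *$k$-type* of a letter with $|\ell|\le k$ is $(\ell,t_1,\dots,t_k)$. A $k$-type is *old* if $|\ell|<k$. It then has a parent $(k-1)$-type.

At stage $k$ we assign to each $k$-type a *cell*. This is a nonempty, open, relatively compact subset of $T$ of diameter at most $1/k$. The closure of the cell of an old type will lie in the cell of its parent. Cells need not be disjoint.

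Suppose the earlier stages are complete. Choose a compact symmetric set $P$ containing $e$, $V_0D$ and all earlier cells. Put $Q=P^{2k+1}$. Choose a symmetric open identity neighbourhood $U$ with $aUa^{-1}\subset V_k$ for all $a\in P^k$.

Choose an admissible tuple $(x_\sigma)$ indexed by the old $k$-types, with each $x_\sigma$ in the cell of its parent. For $k=1$ there are no old types, and we use any admissible tuple. Let $g$ be a sufficiently late term of the sequence in (1). Then
$$Q\cap pHp'^{-1}\subset UH \tag{3}$$
whenever each of $p,p'$ is either $e$ or of the form $gw(x)$. The case $p=e$ follows by inverting the first inclusion in (1).

Condition (3) is open in $(p,p')$, because $Q\setminus UH$ is compact and $H$ is closed. Give each old type $\sigma$ a small cell around $x_\sigma$, and give all types of label $k$ one small cell around $g$. If these cells are small enough, (3) holds for all $p,p'\in\mathcal B_k$. Here $\mathcal B_k$ consists of $e$ and all products $g'y_1\cdots y_r$, $r\ge0$, in which $g'$ lies in the cell around $g$ and the $y_i$ lie in the cells of distinct old types.

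Finally, give the types of label $-k$ a cell inside $O_k$. This completes stage $k$.

The cells of each letter intersect in a single point of $T$. Let $\mu$ be the law of this point. It charges every $O_k$, so $\operatorname{supp}\mu=T$.

**Recovering antecedents.** Let $\mathcal A_k$ be the set of products of those initial segments of good sequences whose labels are all at most $k$. We claim that
$$\mathcal A_kH\mathcal A_k^{-1}\cap V_kD=\varnothing. \tag{4}$$
This holds for $k=0$, since $\mathcal A_0=\{e\}$.

Let $k\ge1$. A segment defining an element of $\mathcal A_k$ has length at most $k$. Its labels exceed $-k$, its $k$-types are distinct, and at most one of its labels equals $k$. Cut it just before that letter, if there is one. Its product then has the form $ap$, with $a\in\mathcal A_{k-1}\cap P^k$ and $p\in\mathcal B_k$.

If (4) fails, there are two such products $ap$ and $a'p'$, and some $r\in pHp'^{-1}$, with $y=ara'^{-1}\in V_kD$. Then $r\in Q$. By (3), $r=uh$ with $u\in U$ and $h\in H$. Hence
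$$aha'^{-1}=(au^{-1}a^{-1})\,y\in V_k^2D\subset V_{k-1}D.$$
This contradicts (4) for $k-1$.

So (4) holds for every $k$. Lemma 1, applied to the good sequences, shows that $\mu$ is not Liouville. ∎

## 3. Using the criterion

Two observations follow directly from (1).

First, if $H$ absorbs $T$ and $T$ lies in a closed subgroup $G'$, then $H\cap G'$ absorbs $T$. So whether $T$ is Liouville does not depend on the ambient group.

Second, absorption pulls back along a quotient map $G\to G/W$. Conversely, if $H$ absorbs $T$ and $W\subset H$, then $H/W$ absorbs the closure of the image of $T$. This is because the sets in (1) are $W$-invariant.

**Lemma 2.** (i) Closed subgroups and Hausdorff quotients of CD groups are CD.

(ii) A group with an open CD subgroup of finite index is CD.

(iii) Let $C$ be a compact normal subgroup on which $G$ acts distally. If $TC/C$ is Liouville, then so is $T$.

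*Proof.* Part (i) follows from the two observations.

(ii) Let $\tau_k$ be the successive return times to the subgroup. They are almost surely finite. By optional stopping, every left translate of $f$ is harmonic for the induced walk on the subgroup. Hence $X_{\tau_k}\cdot f=f$, and so $Z=f$ almost surely. Now (2) gives $X_1\cdot f=f$ almost surely.

(iii) Let $z$ have the convergence property in Theorem A(b), and let $H$ be its stabilizer. The image of $z$ in the space of $C$-orbits has the same property for $TC/C$, so it is fixed by $T$. Thus $T\subset CH$.

The action $(c,h)\cdot k=c\,hkh^{-1}$ of $C\rtimes H$ on $C$ is distal. The action of $CH$ on $Cz$ is a factor of it, via $k\mapsto kz$. Factors of compact distal flows are distal. Therefore $g_jz\to z$ and $g_jx_1z\to z$ force $x_1z=z$. This holds for a dense set of $x_1\in T$, so $T$ fixes $z$. ∎

**Lemma 3.** (i) If $G\ne\{e\}$ and $B(G)=\{e\}$, then $\{e\}$ absorbs $G$.

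(ii) If $z^jcz^{-j}\to e$ for some $c\ne e$, then $G$ is not CD.

*Proof.* (i) Given $x$, list the elements $w(x)w'(x)^{-1}$, together with one nontrivial element, as $c_1,\dots,c_m$. Let $G$ act by conjugation on its one-point compactification, and diagonally on the $m$-th power of that space.

The orbit closure of $(c_1,\dots,c_m)$ contains a minimal set. Each coordinate projection of this set is minimal, so it is either $\{\infty\}$ or a compact invariant subset of $G$. In the second case it is $\{e\}$. Thus some sequence $g_j$ conjugates each $c_i$ towards $e$ or $\infty$. Since one $c_i$ is nontrivial, $g_j\to\infty$. This gives (1).

(ii) Let $H=\overline{\langle z\rangle}$. It is abelian, so $c\notin H$. Let $T$ be the closed semigroup generated by $z$ and $c$. Every finite product of $z$ and $c$ has the form $kz^m$ with $z^jkz^{-j}\to e$. Hence tuples of such products satisfy (1) with $g_j=z^j$. ∎

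**The discrete criterion.** Let $G$ be countable and discrete. By Lemma 3(i), the kernel of a nontrivial ICC quotient absorbs $G$. Conversely, suppose a proper subgroup $H$ absorbs $G$, and pass to the quotient by its normal core. A finite conjugacy class $F$ satisfies $g_jFg_j^{-1}=F$. By (1) it lies in $H$, so it is trivial. The quotient is therefore ICC.

The next lemma expresses the effect of rewriting words.

**Lemma 4.** Suppose $H$ absorbs $T$, and $T$ generates a dense subgroup of $G$. Let $V$ be a closed normal subgroup. Assume either that $V$ is central, or that $V$ is a closed subgroup of a Euclidean space and conjugation on $V$ is induced by an orthogonal representation $\rho$.

If $c(x)=w(x)w'(x)^{-1}$ lies in $V$ for all $x$ in an open set $O\subset T^n$, then $c(O)$ lies in the normal core of $H$.

*Proof.* In the central case, (1) gives $c(x)\in H$ for a dense set of $x\in O$, which suffices.

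In the other case, $R=\overline{\rho(T)}$ is a compact semigroup of orthogonal matrices. It is therefore a group, and it contains $\rho(G)$. Fix $x\in O$ and $\varepsilon>0$. Choose an admissible tuple $(x',s_1,\dots,s_m)$ such that $x'\in O$, $\|c(x')-c(x)\|<\varepsilon$, and the $\rho(s_i)$ are $\varepsilon$-dense in $R$.

Pass to a subsequence with $\rho(g_j)\to r$. Applying (1) to the words $s_iw$ and $s_iw'$ gives $r\rho(s_i)c(x')\in H$ for all $i$. The matrices $r\rho(s_i)$ are again $\varepsilon$-dense in $R$. Letting $\varepsilon\to0$ gives $Rc(x)\subset H$. ∎

## 4. Compactly generated CD groups have polynomial growth

**Proposition 5.** A compactly generated totally disconnected CD group has a compact open normal subgroup.

*Proof.* **Step 1: Dietzmann's argument.** Suppose $c\in B(G)$ lies in a compact subgroup. We show that its normal closure is relatively compact.

Let $D$ be the set of conjugates of $c^{\pm1}$, and let $U$ be a compact open subgroup. Choose a finite $F\subset D$ with $D\subset FU$, and $m\ge1$ with $f^m\in U$ for all $f\in F$. Since $D$ is conjugation invariant, $D^kU=F^kU$.

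If $k>m|F|$, some $f$ occurs at least $m$ times in any product of $k$ elements of $F$. Move $m$ of these occurrences to the right end, conjugating the other factors. This shows $D^kU\subset D^{k-m}U$. So $\langle D\rangle$ is relatively compact.

**Step 2: a minimal counterexample.** Suppose the proposition fails for $G$. Let $\mathcal N$ be the set of closed normal subgroups $N$ for which $G/N$ has no compact open normal subgroup. Take a chain $(N_i)$ in $\mathcal N$, and put $N=\overline{\bigcup N_i}$.

Suppose $N\notin\mathcal N$. By [FHTV], $G/N$ is compact-by-(finitely generated virtually nilpotent). By (F4), $N$ is the normal closure of a compact set $\Sigma$.

Let $U$ be a compact open subgroup of $N$, and let $S$ be a compact symmetric generating set of $G$. The open subgroups $N_iU$ cover $N$. So one of them contains $\Sigma$ and all $sUs^{-1}$ with $s\in S$. This $N_iU$ is normal in $G$, and hence equals $N$. Then $N/N_i$ is compact, which contradicts $N_i\in\mathcal N$.

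By Zorn's lemma we may pass to a quotient and assume that $\mathcal N$ contains only the trivial subgroup. In particular, $G$ has no nontrivial compact normal subgroup.

**Step 3.** By Step 1, $B(G)$ meets every compact subgroup trivially. It is therefore discrete and torsion-free. By Lemma 3(i) it is nontrivial. Let $A$ be the subgroup generated by one nontrivial conjugacy class in $B(G)$. That class is finite, so $A$ has open centralizer.

Choose a compact open normal subgroup $W/A$ of $G/A$, and a compact open subgroup $U\subset W$ that centralizes $A$. Since $UA$ has finite index in $W$, the normal core $U_1$ of $U$ in $W$ is open.

The discrete group $W/U_1$ contains the torsion-free group $A$ with finite index, so its finite subgroups have bounded order. Hence $W$ has a largest compact normal subgroup. That subgroup is open, and it is normal in $G$. This is a contradiction. ∎

Now let $G$ be any compactly generated CD group. Proposition 5, applied to $G/G^0$, gives an open normal almost connected subgroup of $G$. This subgroup has a largest compact normal subgroup $K$, and $G/K$ is a Lie group.

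The component group of $G/K$ is virtually nilpotent by [FHTV]. If some $\operatorname{Ad}z$ on $G/K$ had an eigenvalue off the unit circle, then $z$ or $z^{-1}$ would contract a nontrivial element. Lemma 3(ii) excludes this.

By (F1), $G/K$ has polynomial growth, and hence so does $G$. By Lemma 3(ii) and (F3), $G$ is distal. So conditions 1 and 2 of Theorem B are necessary.

## 5. Completion of the proof of Theorem B

Let $L$ be a closed cocompact subgroup of $N\rtimes K$, as in (F2).

**Lemma 6.** We have $B(L)=L\cap Z(N)$. For every finite $F\subset L\setminus B(L)$, there are $g_j\in L$ with $g_jcg_j^{-1}\to\infty$ for all $c\in F$.

*Proof.* Conjugation on $Z(N)$ factors through $K$, so $L\cap Z(N)\subset B(L)$.

For $c\in L$, the map $n\mapsto ncn^{-1}c^{-1}$ on $N$ is polynomial in exponential coordinates. Suppose it is constant, and write $c=mk$ with $m\in N$ and $k\in K$. Then $k$ acts on $N$ as an inner automorphism. This automorphism is unipotent and lies in a compact group, so it is trivial. Thus $k=e$ and $c\in Z(N)$.

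Given a finite $F\subset L\setminus Z(N)$, we can therefore choose $Y$ in the Lie algebra of $N$ so that all the corresponding polynomials are nonconstant on $\exp(\mathbb RY)$. By cocompactness, $\exp(jY)=b_jg_j$ with $(b_j)$ bounded and $g_j\in L$. Then $g_jcg_j^{-1}\to\infty$ for all $c\in F$. This proves both assertions. ∎

Put $B=B(L)$. Let $M$ be the kernel of the adjoint action of $L$ on the Lie algebra of $L/B$.

**Proposition 7.** (i) If $M$ is not open, then $\{e\}$ absorbs $L$.

(ii) If a nonzero continuous homomorphism $\chi:L\to\mathbb Z$ vanishes on $M$, then $\{e\}$ absorbs one of the semigroups $\{\chi>0\}$ and $\{\chi<0\}$.

*Proof.* In case (i), put $T=L$.

In case (ii), there is a sign such that, for every $F$, the sequence in Lemma 6 can be chosen with $\pm\chi(g_j)\ge0$. Otherwise, apply that lemma to the union of a counterexample for each sign, and pass to a subsequence of constant sign. Replacing $\chi$ by $-\chi$ if necessary, assume the sign is $+$. Put $T=\{\chi>0\}$. Multiplying the $g_j$ on the left by a fixed element of $T$, we may take $g_j\in T$.

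In both cases $T$ is open, $T\cap M$ has empty interior, and $\dim L/B>0$.

For words $w\ne w'$, we claim that the closed set
$$\{x\in T^n: w(x)\equiv w'(x)\bmod B\}$$
has empty interior. Suppose it contains a nonempty open set $O$.

If some index occurs in only one of the two words, varying that coordinate changes only one side modulo $B$. This is impossible. So the words use the same indices. After cancelling their common prefix, we may write $w=x_iv$ and $w'=p\,x_iv'$, where $p$ is a nonempty word.

Replace $x_i$ by $ux_i$, with $u$ near $e$. Comparing the two identities gives
$$u\equiv p(x)\,u\,p(x)^{-1}\pmod B.$$
So $p(O)\subset T\cap M$. But $p(O)$ is open. This contradiction proves the claim.

Thus, for a dense set of $x\in T^n$, all the elements $w(x)w'(x)^{-1}$ with $w\ne w'$ lie outside $B$. Choose $g_j\in T$ conjugating all of them to infinity. Necessarily $g_j\to\infty$, and (1) holds with $H=\{e\}$. ∎

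### Necessity of condition 3

Let $G$ be CD, and take $L=G/C$ as in (F2). By Proposition 7(i), $M$ is open.

Suppose $L/M$ is infinite. It is finitely generated and virtually nilpotent, so it has a finite-index subgroup $L_1/M$ that maps onto $\mathbb Z$. Proposition 7(ii) applies to $L_1$, and contradicts Lemma 2(i).

So $M$ has finite index. By its definition, $[M,L^0]\subset B(L)$. Since $C$ is compact, the preimage of $B(L)$ is $B(G)$. The preimage of $M$ is the required subgroup $G_1$.

### Sufficiency

We use a standard fact about a subsemigroup $T$ of a virtually nilpotent group. By polynomial growth, any $a,b\in T$ satisfy a nontrivial relation between positive products of equal length. Cancellation gives $aT\cap bT\ne\varnothing$ and $Ta\cap Tb\ne\varnothing$. Hence, in any group containing a copy of $T$,
$$\langle T\rangle=TT^{-1}=T^{-1}T. \tag{5}$$

**Step 1: a virtually nilpotent group with open centre is CD.** By Lemma 2(ii), we may assume the group is nilpotent. We induct on its class.

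Let $H$ absorb $T$. We may assume that $T$ generates a dense subgroup. Let $V$ be the centre. Lemma 4 applies to the open set $\{(a,b)\in T^2:ab^{-1}\in V\}$, and gives $TT^{-1}\cap V\subset H$. By (5), this intersection is dense in $V$. So $V\subset H$.

The quotient by $V$ is discrete and has smaller class. Induction gives $T\subset H$.

**Step 2: reductions.** Let $G$ satisfy conditions 1–3. By Lemma 2(ii), we may assume $[G,G^0]\subset B(G)$. These hypotheses pass to closed subgroups, using (F2). So it suffices to treat a closed semigroup $T$ that generates a dense subgroup.

By Lemma 2(iii), we may also replace $G$ by $L=G/C$. Since $L^0=G^0C/C$, we have
$$[L,L^0]\subset V:=B(L)\cap L^0.$$
By Lemma 6, $V$ is a closed subgroup of the vector group $Z(N)$. The action of $L$ on $Z(N)$ factors through $K$, so it preserves an inner product. Thus Lemma 4 applies to $V$.

**Step 3: rewriting words.** Let $H$ absorb $T$, and let $W$ be the intersection of $V$ with the normal core of $H$.

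Take $x,y,s\in T$ with $u=x^{-1}y\in L^0$. This is an open condition on $(x,y,s)$. Since $u$ is central modulo $V$, both $(yx)(xy)^{-1}$ and $(ysx)(xsy)^{-1}$ lie in $V$. By Lemma 4, both lie in $W$.

Modulo $W$, the element $u$ therefore commutes with $x$ and with $sx$, and hence with $s$. Since $s\in T$ is arbitrary, $u$ is central modulo $W$.

Let $A$ be the closed normal subgroup of elements of $L^0$ that are central modulo $W$. We have shown that the image $T'$ of $T$ in $L/A$ embeds in $L/L^0$. The latter group is virtually nilpotent, by Gromov's theorem. By (5), $\langle T'\rangle=T'^{-1}T'$, and so $\langle T'\rangle$ meets $L^0/A$ trivially. But $\langle T'\rangle$ is dense and $L^0/A$ is open. Hence $A=L^0$.

Thus $L/W$ has open centre and is virtually nilpotent. It is CD by Step 1, so $T\subset H$. This proves Theorem B. ∎

## 6. Proof of Theorem C

Let $G$ consist of the matrices
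$$\begin{pmatrix}1&a&b&x\\0&1&k&y\\0&0&\epsilon&z\\0&0&0&1\end{pmatrix},
\qquad a,b,k\in\mathbb Z,\quad x,y,z\in\mathbb R,\quad \epsilon=\pm1.$$
Put $G^+=\{\epsilon=1\}$ and $M=\{\epsilon=1,\ k=0\}$. Let $V=I+\mathbb RE_{14}$, a central subgroup. The group $M$ is open, normal and nonabelian, with $[M,M]\subset V$. The quotient $G/M$ is the infinite dihedral group.

**An adapted non-Liouville measure on $G^+$.** The group $G^+$ is cocompact in $U_4(\mathbb R)$, so $B(G^+)=V$. The kernel of its action on the Lie algebra of $G^+/V$ is $M$. Apply Proposition 7(ii) with $\chi=k$. Each of the semigroups $\{k>0\}$ and $\{k<0\}$ generates $G^+$ as a group. So Theorem A gives an adapted non-Liouville measure.

**The positive assertions.** We first show that a closed semigroup $T\subset G$ is Liouville whenever $T\cap M$ is noncommutative.

Let $H$ absorb $T$. Since $M$ is open, there is an admissible noncommuting pair in $T\cap M$. Its commutator is central, so it lies in $H$ by (1). Thus $W=H\cap V$ is nontrivial, and $V/W$ is compact.

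The group $G^+/V$ is nilpotent of class two, so it is CD by Theorem B. By Lemma 2(ii) and (iii), $G/W$ is CD. Hence $T\subset H$.

This covers $T=G^+$, and so all non-degenerate measures on $G^+$.

Now suppose that $T$ generates a dense subgroup of $G$. Its image generates $G/M$, so it contains a reflection. Reflections are involutions and invert all translations. The image is therefore a group, and equals $G/M$.

Put $\Lambda=\langle T\cap M\rangle$. If $s,t\in T$ have the same image in $G/M$, choose $r\in T$ with $sr\in M$. Then $st^{-1}=(sr)(tr)^{-1}\in\Lambda$. So the cosets $\Lambda t$, $t\in T$, correspond bijectively to $G/M$, and right multiplication by each element of $T$ permutes them.

It follows that $\langle T\rangle=\Lambda T$ and $\langle T\rangle\cap M=\Lambda$. Thus $\Lambda$ is dense in $M$, and $T\cap M$ is noncommutative. So $T$ is Liouville. ∎

## 7. Proof of Theorem D

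### Part (a)

Give $G$ a right-invariant Riemannian metric, with distinct components at infinite distance. Left translation by $g$ is $\|\operatorname{Ad}g\|$-Lipschitz. Since $\operatorname{Ad}G$ is unipotent, $\|\operatorname{Ad}g\|$ is bounded by a polynomial in $|g|$.

Let $f$ be harmonic and left uniformly continuous, with $|f|\le1$. Fix $\varepsilon>0$. For every $m\ge2$ there is a finite set $Y_m$ with the following two properties.

- $|Y_m|\le C_\varepsilon m^{d}$, where $d$ depends only on $G$.
- For each $x$ with $|x|\le m$, some $y\in Y_m$ satisfies $|f(gx)-f(gy)|\le\varepsilon$ for all $|g|\le m$.

Indeed, take a maximal separated subset of the word ball of radius $m$, at a sufficiently small inverse-polynomial scale. Its cardinality is bounded by polynomial volume growth.

For $y\in G$, define
$$S_n(y)=\sum_{k=1}^n f(X_{k-1}^{-1}y)\,\bigl(f(\xi_k)-f(e)\bigr).$$
For fixed $y$ this is a martingale with increments bounded by $2$. The Azuma–Hoeffding exponential bound gives
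$$\mathbb E\max_{y\in Y_m}S_n(y)\le\sqrt{8n\log|Y_m|}.$$
On the other hand, $\mathbb E[f(\xi_k\cdots\xi_n)\mid\xi_k]=f(\xi_k)$. Therefore
$$\mathbb E S_n(X_n)=n\operatorname{Var}f(\xi_1).$$

Take $m=nR$. If all $n$ steps have length at most $R$, then $S_n(X_n)\le\max_{Y_m}S_n+2n\varepsilon$. In every case, $S_n(X_n)\le\max_{Y_m}S_n+4n$. Hence
$$\operatorname{Var}f(\xi_1)\le\sqrt{\frac{8\log|Y_{nR}|}{n}}+2\varepsilon+4n\,\mu(|g|>R).$$

Put $n=\lceil\varepsilon^{-1}\log R\rceil$, and let $R\to\infty$ along a sequence realizing the hypothesis. We obtain $\operatorname{Var}f(\xi_1)\le\sqrt{8d\varepsilon}+2\varepsilon$. Since $\varepsilon$ is arbitrary, $f(s)=f(e)$ on $\operatorname{supp}\mu$. Applying this to every left translate of $f$ proves (a).

### Part (b)

We make the recovery of antecedents quantitative on the semigroup $\{k>0\}\subset G^+$.

Choose an integer $q$ with $\alpha q<q-5$. Let $\kappa$ be a sufficiently large integer depending on $q$. For $r\ge0$, put
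$$n_r=(r+1)^{q-4},\qquad A_r=2^{\kappa r^q},\qquad \delta_{r+1}=2^{-r-3}n_r^{-3}A_r^{-1}.$$

A letter now has a level $\ell\ge1$, with $\mathbb P(\ell>r)=(r+1)^{5-q}$. It also has independent digits $t_r$, $r\ge1$, where $t_r$ is uniform on $2^rn_r^2$ values. For $r\ge\ell$, its $r$-type is $(\ell,t_1,\dots,t_r)$.

We will choose a number $\theta_\sigma\in[0,\delta_r]$ for each $r$-type $\sigma$. For a letter, let $\theta$ be the sum of these numbers over all its types. Let $\mu$ be the law of
$$(I+A_\ell E_{12})(I+E_{23})(I+\theta E_{34}).$$
This matrix has word length $O(A_\ell)$. Since $\mathbb E\ell^{\alpha q}<\infty$, the required moment is finite.

For a string $v$ of letters, let $\pi(v)$ be the upper left $3\times3$ block of its product, and let $J(v)$ be the $(1,4)$ entry. The map $\pi$ is multiplicative and depends only on the levels. Matrix multiplication gives
$$J(v)=\sum_i\theta_iP_i,\qquad P_i=\sum_{j\le i}(i-j+1)A_{\ell_j},$$
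where $P_i$ is the $(1,3)$ entry after $i$ steps.

Call a string *$r$-short* if it has at most $n_r$ letters, all of level at most $r$ and with distinct $r$-types. For such a string, define $J_r$ by omitting from $J$ the contributions of all types beyond stage $r$. Then $J_r$ depends only on the sequence of $r$-types. The omitted terms are nonnegative, and
$$0\le J-J_r\le n_r^3A_r\cdot2\delta_{r+1}=2^{-r-2}. \tag{6}$$

Put $c_i=\sum_{j\le i,\ \ell_j=r}(i-j+1)$. For large $\kappa$,
$$0\le P_i-c_iA_r\le n_r^2A_{r-1}\le A_r/2.$$
The integers $c_i$ vanish before the first letter of level $r$. From that letter on, they are positive and strictly increasing. Define $c_v(\sigma)=c_i$ if the $i$-th letter has $r$-type $\sigma$, and $c_v(\sigma)=0$ if $\sigma$ does not occur.

**Choosing the numbers $\theta_\sigma$.** Inductively in $r$, we arrange that
$$|J_r(v)-J_r(v')|>5\quad\text{for all $r$-short $v,v'$ with }c_v\ne c_{v'}. \tag{7}$$
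Choose the stage-$r$ numbers independently and uniformly in $[0,\delta_r]$. If $c_v\ne c_{v'}$, one of them has a coefficient of absolute value at least $A_r/2$ in $J_r(v)-J_r(v')$. So this pair violates (7) with probability at most
$$\frac{20}{\delta_rA_r}\le 2^{-\kappa r^{q-1}+O_q(r)}.$$
There are $2^{O_q(r^2)}$ types, and hence $2^{O_q(r^{q-2})}$ relevant pairs of type sequences. For large $\kappa$, the union bound is less than $1$ for every $r$. Fix choices satisfying (7).

**Recovering antecedents.** Call an infinite sequence of letters good if, for every $r\ge1$, its first $n_r$ letters have distinct $r$-th digits and include a letter of level greater than $r$. The probability of failure is at most
$$\sum_{r\ge1}\bigl(2^{-r-1}+e^{-r-1}\bigr)<1.$$
Any prefix of a good sequence whose levels are at most $r$ is $r$-short. We claim that two such prefixes with $\pi(v)=\pi(v')$ satisfy
$$|J(v)-J(v')|\le1-2^{-r}\quad\text{or}\quad |J(v)-J(v')|\ge3+2^{-r}. \tag{8}$$

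For $r=0$ both prefixes are empty. Let $r\ge1$. If $c_v\ne c_{v'}$, then (8) follows from (6) and (7).

Suppose $c_v=c_{v'}$. Cut each string just before its first letter of level $r$, or at its end if there is none. This gives $v=ab$ and $v'=a'b'$, where $b$ and $b'$ have the same sequence of $r$-types. Hence $\pi(a)=\pi(a')$, and the values of $P_i$ along $b$ and $b'$ agree. By (6), the contributions of $b$ and $b'$ to $J$ differ by at most $2^{-r}$. Now (8) follows from the induction hypothesis for $a,a'$.

Let $\mathcal A$ be the set of positions of good paths. By (8), $\mathcal A\mathcal A^{-1}$ misses the following open subset of $G^+$:
$$D=\{u\in(G^+)^0:1<u_{14}<3\}.$$

It remains to check that $D$ meets $G_\mu$. Take two letters of level $1$ with the same first digit and different second digits. Placing one fixed letter of level $2$ before each, (6) and (7) show that their values $\theta,\theta'$ differ. The quotient of the two corresponding steps lies in $G_\mu\cap(G^+)^0$. Its $(1,4)$ entry is $A_1(\theta-\theta')$, which is nonzero and has absolute value less than $1$. Some integer power of this quotient therefore lies in $D$.

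By Lemma 1, $\mu$ is not Liouville. ∎
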